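\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}[proposition]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\TO}{\mathrm{Top}/\mathrm O}
\newcommand{\Part}[2]{\medskip\noindent\emph{Part #1. #2}\smallskip}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Strong approximation of higher order Sobolev homeomorphisms and exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every integer $k\ge1$ and every $1\le p<\infty$, we prove that in dimensions $2$ and $3$ each bi-Lipschitz map of class $W^{k,p}$ is a strong $W^{k,p}$ limit of uniformly bi-Lipschitz diffeomorphisms. On a cube of dimension $m\ge5$, the same statement holds if and only if $(k-1)p\ge m$ or the group $\pi_{\lfloor (k-1)p\rfloor+1}(\TO)$ is trivial. In particular it fails in $W^{2,2}$. This settles the higher order Ball--Evans problem for bi-Lipschitz maps of a cube in every dimension other than four.
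\end{abstract}

\section{Introduction}

In nonlinear elasticity, a deformation of a body $\Omega\subset\R^m$ is an injective Sobolev map $f:\Omega\to\R^m$. Convolution does not preserve injectivity, and the Ball--Evans problem \cite{Ball} asks whether a homeomorphism of class $W^{k,p}$ is nevertheless a strong limit of diffeomorphisms. The case $k=2$ arises in second gradient models, whose energies have the form
\begin{equation}\label{energy}
\int_\Omega W(Df)+|D^2f|^p ,
\end{equation}
with $W$ continuous on invertible matrices and blowing up as the determinant tends to zero.

For $k=1$ and $m=2$, the answer is positive by the work of Iwaniec, Kovalev and Onninen \cite{IKO} and of Hencl and Pratelli \cite{HP}. Daneri and Pratelli \cite{DP} approximate planar bi-Lipschitz maps in $W^{1,p}$ with control of the bi-Lipschitz constant. For $k=1$, $m\ge4$ and small $p$, there are counterexamples, which are not bi-Lipschitz \cite{CHT}.

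Much less is known when $k\ge2$, where piecewise affine maps are no longer admissible. Campbell and Hencl \cite{CH} approximate a planar $W^{2,1}$ homeomorphism with positive Jacobian outside a set of small measure, and leave open the approximation on the whole domain; see also the survey \cite{Hencl}. To our knowledge, the question was open even for planar bi-Lipschitz maps.

We answer it for bi-Lipschitz maps. An \emph{embedding} is a continuous injective map from an open subset of $\R^m$ into $\R^m$. It is \emph{regular} on an open set if it is $C^\infty$ there with invertible differential. We say that $f$ is \emph{approximable} in $W^{k,p}(\Omega)$ if it is the strong limit of regular embeddings of $\Omega$ having a common bi-Lipschitz constant. For $k=2$, the energy \eqref{energy} converges along such a sequence. Throughout the paper $k\ge1$, $1\le p<\infty$ and
\[
q=(k-1)p .
\]

\begin{theorem}\label{thmLow}
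Let $m\in\{2,3\}$ and let $\Omega\subset\R^m$ be a bounded Lipschitz domain. Every $L$-bi-Lipschitz map $f\in W^{k,p}(\Omega;\R^m)$ is approximable. The approximating maps can be taken to be diffeomorphisms onto $f(\Omega)$ that agree with $f$ on $\partial\Omega$, with a bi-Lipschitz constant depending only on $m$, $k$ and $L$.
\end{theorem}

When $q\ge m$, this conclusion holds in any dimension by mollification alone; see Section~\ref{secLow}. In the remaining range, the answer in high dimensions is governed by the space $\TO$ which classifies smooth structures. We write $Q_r=(-r,r)^m$ and $Q=Q_1$.

\begin{theorem}\label{thmHigh}
Let $m\ge5$ and $q<m$. Every bi-Lipschitz map in $W^{k,p}(Q;\R^m)$ is approximable if and only if $\pi_{\lfloor q\rfloor+1}(\TO)\simeq\{0\}$.
\end{theorem}

The group $\pi_i(\TO)$ is $\Z/2$ for $i=3$ and is trivial for the other $i\le6$. For $i\ge7$ it is the finite group $\Theta_i$ of homotopy spheres \cite{KM,KS}. Thus, for $k=2$, $m\ge5$ and $p<m$, approximation holds if $p\in[1,2)\cup[3,6)\cup[11,12)$ and fails if $p\in[2,3)\cup[6,11)$. In Section~\ref{secRemarks} we also give counterexamples in which no bound is imposed on the approximating diffeomorphisms. We do not settle dimension four, nor the case of degenerate homeomorphisms in dimensions two and three.

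The obstruction disappears if a small singular set is allowed. Let $R_i$ be the class of bi-Lipschitz maps $g:Q\to\R^m$ that are regular outside a finite union $T$ of $i$ dimensional planes and satisfy $|D^jg|\le C\dist(\cdot,T)^{1-j}$ for $1\le j\le k+1$.

\begin{theorem}\label{thmR}
Let $m\ge5$ and $q<m$. Every bi-Lipschitz map in $W^{k,p}(Q;\R^m)$ is the strong limit of a uniformly bi-Lipschitz sequence in $R_{m-\lfloor q\rfloor-1}$.
\end{theorem}

Our starting point is Bethuel's method of good and bad cubes \cite{Bethuel}, in the higher order form that Bousquet, Ponce and Van Schaftingen \cite{BPVS} developed for maps into manifolds. Here the constrained quantity is $Df$, which stays in a compact set of invertible matrices and, for $k\ge2$, belongs to $W^{1,q}$ by the Gagliardo--Nirenberg inequality. The cubes of size $\eta$ on which $f$ is far from affine have total volume $o(\eta^q)$. As in \cite{BPVS}, this pays for any modification on these cubes whose $k$th derivatives are of order $\eta^{1-k}$. The opening and thickening constructions of \cite{BPVS} cannot be applied to a gradient, and we produce such a modification with the following tools:

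\begin{description}
\item[Gluing] An embedding that is close to $f$ on part of the domain is joined to $f$ by a homeomorphism, with no regularity.
\item[Adaptive smoothing] A convolution with variable radius yields a regular embedding on the good cubes and near a generic skeleton of dimension $\lfloor q\rfloor$.
\item[Straightening] Smoothing theory turns the glued homeomorphism into a diffeomorphism when a class with values in $\TO$ vanishes. It gives no estimate on derivatives.
\item[Taming] This diffeomorphism is replaced by one with scale invariant bounds. The reason is that a ball carries only finitely many relative smooth structures.
\end{description}

Extracting uniform bounds from a topological approximation theorem by compactness is an idea of Carleson \cite{Carleson}, developed by V\"ais\"al\"a and Tukia \cite{Vaisala,TV}. Kiikka \cite{Kiikka} used it for uniform approximation by diffeomorphisms when $m\le3$. Exotic spheres appear as obstructions to smoothing homeomorphisms in the work of Munkres \cite{Munkres}, and as obstructions to bi-Lipschitz $W^{2,p}$ extension in the work of Gong \cite{Gong}.

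Constants may always depend on $m$ and $k$. We denote by $B_r(x)$ the open ball, and $B_r=B_r(0)$.

\section{Gluing}

\begin{definition}
A \emph{scale} is a function $\psi:\R^m\to[0,\infty)$ with Lipschitz constant at most $1/100$. We set $U_\psi=\{\psi>0\}$ and, for $X\subset U_\psi$ and $0<t\le10$,
\[
X[t]=\bigcup_{x\in X}B_{t\psi(x)}(x).
\]
\end{definition}

On $B_{10\psi(x)}(x)$ we have $0.9\le\psi/\psi(x)\le1.1$, so that $X[s][t]\subset X[s+1.1t]$. If two homeomorphisms satisfy $|G-\Id|\le a\psi$ and $|H-\Id|\le b\psi$ with $a,b\le1$, then
\begin{equation}\label{compose}
|G\circ H-\Id|\le2(a+b)\psi,\qquad |H^{-1}-\Id|\le2b\psi .
\end{equation}
An \emph{isotopy} is a continuous family $(H_t)_{t\in[0,1]}$ of homeomorphisms with $H_0=\Id$.

\begin{proposition}\label{glue}
For every $0<\varepsilon\le1$ there exists $\delta>0$ with the following property. Let $\psi$ be a scale, let $X,Y\subset U_\psi$, and let $h$ be an embedding of $X[1]$ such that $|h-\Id|\le\delta\psi$ and $h=\Id$ on $X[1]\cap Y[1]$. Then there is an isotopy $(H_t)$ of $\R^m$ such that
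\begin{enumerate}[$(i)$]
\item $H_1=h$ on $X$,
\item $H_t=\Id$ on $Y$ and outside $X[1]$,
\item $|H_t-\Id|\le\varepsilon\psi$.
\end{enumerate}
\end{proposition}

On a single ball, this is the deformation theorem of Edwards and Kirby \cite[Theorem~5.1]{EK}:

\begin{fact}\label{EK}
For all $\rho,\varepsilon>0$ there exists $\delta>0$ with the following property. Let $D\subset\R^m$ and let $h$ be an embedding of $B_3$ such that $|h-\Id|\le\delta$ and $h=\Id$ on $B_3\cap(D+B_\rho)$. Then there is an isotopy $(H_t)$ of $\R^m$, fixed on $D$ and outside $B_3$, such that $|H_t-\Id|\le\varepsilon$ and $H_1=h$ on $B_2$.
\end{fact}

In \cite{EK}, $h$ is deformed through embeddings $h_t$, unchanged outside a compact subset of $B_3$, to one which is the identity on $B_{5/2}$; we take $H_t=h_t^{-1}\circ h$. The number $\delta$ is independent of $D$, because $D\cap B_3$ may be replaced by the union of the cubes meeting it in a fixed fine grid, and there are finitely many such unions.

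The next lemma reduces global statements to local ones in a bounded number of steps.

\begin{lemma}\label{cover}
There exist an integer $N$ and $0<\rho<1$, depending only on $m$, with the following property. Given a scale $\psi$ and $X,Y\subset U_\psi$, there are sets $\cA_1,\dots,\cA_N\subset X$, open sets $D_1,\dots,D_N$ containing $Y$, and open sets $V_0=Y[1],V_1,\dots,V_N$ with $V_N\supset X$, such that, writing $r_a=\psi(a)/10$,
\begin{enumerate}[$(i)$]
\item the balls $B_{5r_a}(a)$, $a\in\cA_i$, are disjoint and locally finite in $U_\psi$,
\item $D_i\subset V_{i-1}$, and $(D_i\cap B_{5r_a}(a))+B_{\rho r_a}\subset V_{i-1}$ for $a\in\cA_i$,
\item $V_i\subset D_i\cup\bigcup_{a\in\cA_i}B_{r_a}(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal set $\cA\subset X$ for which the balls $B_{r_a/5}(a)$ are disjoint. The balls $B_{r_a/2}(a)$ cover $X$. By comparison of volumes, the balls $B_{5r_a}(a)$ are locally finite in $U_\psi$ and each meets fewer than $N=N(m)$ others. Hence $\cA$ splits into $N$ classes satisfying $(i)$. Let $Z_i$ be the union of $Y$ and of the balls $B_{r_a/2}(a)$ with $a\in\cA_1\cup\dots\cup\cA_i$. With $t_i=100^{-i}$, set
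\[
V_i=Z_i[t_i],\qquad D_i=Z_{i-1}[t_i],\qquad \rho=t_N .
\]
Property $(ii)$ follows from $D_i[t_i]\subset V_{i-1}$, and $(iii)$ from $B_{r_a/2}(a)[t_i]\subset B_{r_a}(a)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{glue}]
We construct embeddings $h_i$ of $X[1]$ that equal $\Id$ on $X[1]\cap V_i$, starting from $h_0=h$. For $a\in\cA_i$, rescale $B_{r_a}(a)$ to $B_1$ and apply Fact~\ref{EK} to $h_{i-1}$ and $D_i\cap B_{5r_a}(a)$, as Lemma~\ref{cover}~$(ii)$ allows. The resulting isotopies have disjoint supports. Together they define an isotopy $(H^i_t)$ of $\R^m$; continuity on $\{\psi=0\}$ holds because the displacement is at most $\psi$. It is fixed on $D_i$ and outside $X[1]$. By Lemma~\ref{cover}~$(iii)$, we may take $h_i=(H^i_1)^{-1}\circ h_{i-1}$.

By induction and \eqref{compose}, the ratios $|H^i_t-\Id|/\psi$ and $|h_i-\Id|/\psi$ are bounded by numbers that depend only on $\delta$ and tend to $0$ with it. For $\delta$ small, all $N$ steps are thus possible, and $H_t=H^1_t\circ\dots\circ H^N_t$ has the required properties.
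\end{proof}

\section{Adaptive smoothing}

Let $f$ be an $L$-bi-Lipschitz map on an open set $\Omega$ and let $\psi$ be a scale.

\begin{definition}
A map $g$ is \emph{$\varepsilon$-close} to $f$ at scale $\psi$ if $g=f\circ H$, where $H$ is a homeomorphism of $\R^m$, equal to $\Id$ outside $\Omega$, with $|H-\Id|\le\varepsilon\psi$. Given $M\ge1$, a map $g$ is \emph{$M$-tame} at scale $\psi$ on an open subset of $U_\psi$ if it is regular there and
\[
|(Dg)^{-1}|\le M,\qquad |D^jg|\le M\psi^{1-j}\quad\text{for }1\le j\le k+1 .
\]
\end{definition}

\begin{lemma}\label{bilip}
If $U_\psi\subset\Omega$ and $g$ is $1$-close to $f$ and $M$-tame on $U_\psi$, then $g$ is $L^2M$-bi-Lipschitz.
\end{lemma}

\begin{proof}
Both $H$ and $H^{-1}$ are continuous, locally $LM$-Lipschitz on $U_\psi$, and equal to $\Id$ elsewhere. Splitting a segment at its first and last points outside $U_\psi$ shows that they are $LM$-Lipschitz on $\R^m$.
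\end{proof}

Fix $\varphi\in C_c^\infty(B_1)$ with integral $1$ and vanishing moments of orders $1,\dots,k$. Following \cite[Section~3]{BPVS}, we let
\[
f_\psi(x)=\int_{B_1}\varphi(z)f(x+\psi(x)z)\,dz .
\]
We use this formula only where $B_{\psi(x)}(x)\subset\Omega$ and $\psi$ is \emph{smooth}, by which we mean that $\psi$ is positive, $C^\infty$, and $|D^j\psi|\le C(m,k)\psi^{1-j}$ for $j\le k+1$. The $j$th derivative in $x$ of the kernel $\psi(x)^{-m}\varphi((y-x)/\psi(x))$ is then bounded by $C\psi(x)^{-m-j}$. Every polynomial $P$ of degree at most $k$ satisfies $P_\psi=P$, so
\begin{equation}\label{kernel}
|D^j(f_\psi-P)(x)|\le\frac{C}{\psi(x)^{j}}\fint_{B_{\psi(x)}(x)}|f-P|\qquad\text{for }0\le j\le k+1 .
\end{equation}
Good and bad balls are distinguished by the size of
\[
\beta_f(x,r)=\min_{P\text{ affine}}\ \frac1r\sup_{B_r(x)}|f-P| .
\]

\begin{proposition}\label{smooth}
For every $L$ and every $0<\varepsilon\le1$ there exist $\kappa>0$ and $M$ with the following property. Assume that $X[10]\subset\Omega$, that $\psi$ is smooth on $X[10]$, and that $\beta_f(x,10\psi(x))\le\kappa$ for all $x\in X$. Then there is a map $h$, $\varepsilon$-close to $f$ at scale $\psi$, such that $h=f$ outside $X[4]$, $h=f_\psi$ on $X[2]$, and $h$ is $M$-tame on $X[2]$.
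\end{proposition}

\begin{proof}
Let $x\in X$, $r=\psi(x)$, and let $P$ be affine with $|f-P|\le10\kappa r$ on $B_{10r}(x)$. Then $|DP\,v|\ge(1/L-2\kappa)|v|$ for all $v$. By \eqref{kernel}, on $B_{8r}(x)$ we have
\[
|D^j(f_\psi-P)|\le C\kappa r^{1-j}\qquad\text{for }0\le j\le k+1 .
\]
For $\kappa$ small, $f_\psi$ is therefore injective and $M$-tame on this ball, and $|f_\psi-f|\le C\kappa\psi$ there. If $y,y'\in X[4]$ have the same image under $f_\psi$, then $|y-y'|\le CL\kappa(\psi(y)+\psi(y'))$. The two points thus lie in one such ball, and coincide.

By invariance of domain, $f(B_{\psi(y)}(y))\supset B_{\psi(y)/L}(f(y))$. Hence $f^{-1}\circ f_\psi$ is an embedding of $X[4]$ within $CL\kappa\psi$ of the identity. We apply Proposition~\ref{glue} to it, with the sets $X[2]$ and $\emptyset$, and take $h=f\circ H_1$.
\end{proof}

If $k\ge2$, $\Omega$ is a bounded Lipschitz domain and $f\in W^{k,p}$, then the Gagliardo--Nirenberg inequality \cite{Nirenberg} applied to $Df$ gives
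\begin{equation}\label{GN}
\|D^2f\|_{L^q}\le C\|Df\|_{L^\infty}^{1-\frac1{k-1}}\|Df\|_{W^{k-1,p}}^{\frac1{k-1}} .
\end{equation}
Every bad ball carries a definite amount of this norm:

\begin{lemma}\label{bad}
If $k\ge2$, $B_r(x)\subset\Omega$ and $\beta_f(x,r)>\kappa$, then
\[
\int_{B_r(x)}|D^2f|^q\ge c_0r^{m-q},
\]
where $c_0>0$ depends on $\kappa$, $L$ and $q$.
\end{lemma}

\begin{proof}
Let $P$ be the affine map for which $f-P$ and $D(f-P)$ have mean zero on the ball. The map $f-P$ is $2L$-Lipschitz and its modulus exceeds $\kappa r$ somewhere, so $\fint|f-P|\ge c(\kappa,L)r$. By the Poincar\'e inequality, $\fint|f-P|\le Cr^2(\fint|D^2f|^q)^{1/q}$.
\end{proof}

\section{Straightening}

We collect the results of smoothing theory that we need. Let $U\subset\R^m$ be open and let $Z$ be relatively closed in $U$. Consider the smooth structures on the topological manifold $U$ that are standard near $Z$. Two of them, $\Sigma$ and $\Sigma'$, are \emph{equivalent} if $\Sigma'=\phi_1^*\Sigma$ for an isotopy $(\phi_t)$ of $U$ fixed on a neighborhood of $Z$. We denote by $\cS(U,Z)$ the set of equivalence classes.

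\begin{fact}\label{KS}
Let $m\ne4$.
\begin{enumerate}[$(i)$]
\item The isotopy between two equivalent structures can be chosen with $|\phi_t-\Id|$ smaller than any prescribed positive continuous function on $U$.
\item If $m\le3$, then $\cS(U,Z)$ has one element.
\item If $m\ge5$ and the pair $(U,Z)$ is triangulable, then $\cS(U,Z)$ is in bijection with the set of homotopy classes of maps $(U,Z)\to(\TO,*)$. The bijection sends the standard structure to the constant map and commutes with replacing $Z$ by a smaller set.
\item The space $\TO$ is simply connected and all its homotopy groups are finite.
\end{enumerate}
\end{fact}

For $m\ge5$, assertions $(i)$ and $(iii)$ are the theorem that concordance implies isotopy and the classification theorem of Kirby and Siebenmann \cite[Essay~I, Theorem~4.1; Essay~IV, \S10]{KS}. For $m\le3$, assertions $(i)$ and $(ii)$ are the relative form of the uniqueness theorems of Moise and Munkres \cite{Moise,Munkres}; see also \cite{Hamilton} and \cite[Essay~V, \S5]{KS}. For $(iv)$, see \cite{KM} and \cite[Essay~V, \S5]{KS}.

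We shall use two consequences. The set $\cS(U,Z)$ has one element if $(U,Z)$ is triangulable and $U$ deformation retracts onto $Z$. The set $\cS(\R^m,Z)$ is finite if $Z$ is semialgebraic with bounded complement, since $\R^m$ is then obtained from $Z$ by attaching finitely many cells.

An embedding $h$ pulls the standard structure back to a structure $\Sigma_h$. This structure is standard exactly where $h$ is regular, and $\phi^*\Sigma_h=\Sigma_{h\circ\phi}$.

\section{Taming}

The following proposition is the main tool of the paper. It is important that $\delta$ does not depend on $M$.

\begin{proposition}\label{tame}
Let $m\ne4$. For every $L$ and every $0<\varepsilon\le1$ there exists $\delta>0$, and then for every $M$ there exists $M'$, with the following property. Let $f$ be $L$-bi-Lipschitz on $\Omega$, let $\psi$ be a scale with $U_\psi\subset\Omega$, let $Z$ be relatively closed in $U_\psi$, and let $Y[1]\subset Z$. Assume that
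\begin{enumerate}[$(a)$]
\item $h$ is $\delta$-close to $f$, regular near $Z$, and $M$-tame on $Y[1]$,
\item $\cS(U_\psi,Z)$ has one element.
\end{enumerate}
Then there is a map $g$ that is $\varepsilon$-close to $f$, $M'$-tame on $U_\psi$, and equal to $h$ on $Y$.
\end{proposition}

We deduce it from a statement on one ball, in which tameness refers to the constant scale $1$.

\begin{lemma}\label{tameLocal}
Let $m\ne4$. For every $L$ and all $0<\rho,\varepsilon\le1$ there exists $\delta>0$, and then for every $M$ there exists $M'$, with the following property. Let $f$ be $L$-bi-Lipschitz on $B_5$, let $D\subset\R^m$, and let $g$ be a regular embedding of $B_5$ that satisfies $|g-f|\le\delta$ and is $M$-tame on $B_5\cap(D+B_\rho)$. Then there is a diffeomorphism $H$ of $\R^m$, equal to $\Id$ on $D$ and outside $B_4$, such that $|H-\Id|\le\varepsilon$ and $g\circ H$ is $M'$-tame on $B_1$.
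\end{lemma}

\begin{proof}[Proof of Proposition~\ref{tame}]
Apply Lemma~\ref{cover} with $X=U_\psi$. Set $\delta_N=\varepsilon$. Given $\delta_i$, choose $\delta_{i-1}\le\delta_i/4$ such that $11L\delta_{i-1}$ is at most the number $\delta$ that Lemma~\ref{tameLocal} associates with $L$, $\rho$ and $\delta_i/4$. We take $\delta=\delta_0/4$.

By $(b)$ and Fact~\ref{KS}~$(i)$, there is a homeomorphism $\phi$ of $U_\psi$, fixed on $Z$, with $|\phi-\Id|\le\delta\psi$ and such that $h\circ\phi$ is regular on $U_\psi$. It extends by the identity to a homeomorphism of $\R^m$. Starting from $g_0=h\circ\phi$, we construct maps $g_i$ that are $\delta_i$-close to $f$, regular on $U_\psi$, equal to $h$ on $Y$, and $M_i$-tame on $V_i$.

For $a\in\cA_i$, rescale $f$ and $g_{i-1}$ by $u\mapsto u(a+r_a\,\cdot)/r_a$. Since $9\le\psi/r_a\le11$ on $B_{5r_a}(a)$, the rescaled maps differ by at most $11L\delta_{i-1}$, and tameness constants change by a bounded factor. By Lemma~\ref{cover}~$(ii)$, Lemma~\ref{tameLocal} applies with the rescaled set $D_i\cap B_{5r_a}(a)$. The diffeomorphisms so obtained have disjoint supports. They define a homeomorphism $H^i$ of $\R^m$ which is a diffeomorphism of $U_\psi$, fixes $D_i$, and satisfies $|H^i-\Id|\le\delta_i\psi/4$.

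Let $g_i=g_{i-1}\circ H^i$. It is $\delta_i$-close to $f$ by \eqref{compose}. By Lemma~\ref{cover}~$(iii)$ it is $M_i$-tame on $V_i$, where $M_i$ depends only on $L$, $\varepsilon$ and $M_{i-1}$. We conclude with $g=g_N$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{tameLocal}]
Let $\sigma=\rho/10$ and $\varepsilon'=\min\{\varepsilon,\sigma\}/10$. Choose $\delta$ such that $L(L+3)\delta$ is smaller than $\varepsilon'$ and than the number given by Fact~\ref{EK} for $\sigma$ and $\varepsilon'$.

Fix a $\sigma$-dense lattice in $\R^m$. Let $E$ be the set of its points within distance $\sigma$ of $D\cap B_4$, and let $E^n=E+\overline B_{n\sigma}$. Then
\[
D\cap B_4\subset E^1,\qquad E^8\subset B_5\cap(D+B_\rho),
\]
and there are only finitely many possible sets $E$.

Suppose that for some $M$ there are data $(f_i,g_i,D_i)$ for which the conclusion fails with $M'=i$. Translating the targets and passing to a subsequence, we may assume that $E$ is independent of $i$, that $|f_i-f_1|\le\delta$, and that $(g_i)$ converges in $C^1(E^7)$.

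\Part{1}{Reduction to maps that coincide near $E$.}

After discarding enough initial terms, the inverse function theorem shows that the maps $g_i^{-1}\circ g_1$ send $E^6$ into $E^7$, are as close to $\Id$ in $C^1$ as we wish, and are bounded in $C^{k+1}$. Take a smooth function $\chi$ equal to $1$ on $E^5$ and supported in the interior of $E^6$, and set
\[
A_i=\Id+\chi\,(g_i^{-1}\circ g_1-\Id).
\]
We may assume that $\|A_i-\Id\|_{C^1}\le\delta$. Then $A_i$ is a diffeomorphism of $\R^m$ preserving $B_5$, and the derivatives of $A_i^{\pm1}$ of orders $1,\dots,k+1$ are bounded independently of $i$. The regular embeddings $\tilde g_i=g_i\circ A_i$ satisfy $\tilde g_i=g_1$ on $E^5$ and $|\tilde g_i-f_i|\le(L+1)\delta$.

\Part{2}{An invariant with finitely many values.}

For $x\in B_3$ we have $|g_1(x)-f_i(x)|\le2\delta$, while $|f_i-f_i(x)|\ge1/L$ on $\partial B_4$. By homotopy invariance of the degree, $g_1(x)\in\tilde g_i(B_4)$. Hence $h_i=\tilde g_i^{-1}\circ g_1$ is a regular embedding of $B_3$. It equals $\Id$ on $B_3\cap E^5$, and
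\[
|h_i-\Id|\le L\,|f_i\circ h_i-f_i|\le L(L+3)\delta .
\]
Fact~\ref{EK} gives a homeomorphism $H_i$ of $\R^m$ with $|H_i-\Id|\le\varepsilon'$, equal to $h_i$ on $B_2$, and equal to $\Id$ on $E^3$ and outside $B_3$. It is regular near the set
\[
Z=\overline B_{3/2}\cup E^2\cup(\R^m\setminus B_{7/2}).
\]
Since $\cS(\R^m,Z)$ is finite, there is an index $j$ such that $\Sigma_{H_i}$ is equivalent to $\Sigma_{H_j}$ for infinitely many $i$.

\Part{3}{Conclusion.}

For such an $i$, Fact~\ref{KS}~$(i)$ provides a homeomorphism $\phi_i$, fixed on $Z$, with $|\phi_i-\Id|\le\varepsilon'$ and $\Sigma_{H_i\circ\phi_i}=\Sigma_{H_j}$. This means that
\[
\Psi_i=H_i\circ\phi_i\circ H_j^{-1}
\]
is a diffeomorphism of $\R^m$. It is the identity on $E^2$ and outside $B_{7/2}$. On $B_{5/4}\subset H_j(B_{3/2})$ it equals $h_i\circ h_j^{-1}=\tilde g_i^{-1}\circ\tilde g_j$.

The diffeomorphism $H=A_i\circ\Psi_i\circ A_i^{-1}$ is thus the identity on $E^1$ and outside $B_4$, it satisfies $|H-\Id|\le5\varepsilon'\le\varepsilon$, and
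\[
g_i\circ H=\tilde g_j\circ A_i^{-1}\qquad\text{on }B_1 .
\]
As $j$ is fixed, the right-hand side is tame with a constant independent of $i$. This is a contradiction for $i$ large.
\end{proof}

\section{Proof of Theorem~\ref{thmLow}}\label{secLow}

Let $d$ be a regularized distance to $\R^m\setminus\Omega$ \cite[Chapter~VI, \S2]{Stein}. For $\eta>0$ small, $\psi=\eta d$ is a scale which is smooth on $U_\psi=\Omega$ and at most $1$. For every $v\in L^s(\Omega)$ with $1\le s<\infty$,
\begin{equation}\label{averages}
\lim_{\eta\to0}\int_\Omega\fint_{B_{10\psi(x)}(x)}|v(y)-v(x)|^s\,dy\,dx=0 .
\end{equation}
Indeed, this is clear for $v\in C_c(\Omega)$, and the integral is at most $C\|v\|_{L^s}^s$ by Fubini's theorem.

For $j\le k$, apply \eqref{kernel} to the polynomial $P$ of degree at most $j$ such that $D^jP=D^jf(x)$ and the derivatives of $f-P$ of order less than $j$ have mean zero on $B_{\psi(x)}(x)$. The Poincar\'e inequality gives
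\[
|D^jf_\psi(x)-D^jf(x)|\le C\fint_{B_{\psi(x)}(x)}|D^jf-D^jf(x)| .
\]
By \eqref{averages}, $f_\psi\to f$ in $W^{k,p}(\Omega)$.

Let $\delta$ be given by Proposition~\ref{tame} with $\varepsilon=1$, and let $\kappa$ and $M$ be given by Proposition~\ref{smooth} with $\varepsilon=\delta$. Consider the good set
\[
X=\{x\in\Omega:\beta_f(x,10\psi(x))\le\kappa\}.
\]
Since $f$ is differentiable almost everywhere, $|\Omega\setminus X|\to0$ as $\eta\to0$. Moreover,
\begin{equation}\label{badset}
\lim_{\eta\to0}\int_{\Omega\setminus X}\psi^{-q}=0 .
\end{equation}
For $k=1$ this is the previous assertion. For $k\ge2$, Lemma~\ref{bad} bounds the integrand by $C\fint_{B_{10\psi(x)}(x)}|D^2f|^q$, and these averages converge in $L^1(\Omega)$ by \eqref{GN} and \eqref{averages}.

Let $h$ be the map of Proposition~\ref{smooth}. The closure $Z$ of $X[1]$ in $\Omega$ lies in $X[2]$, and $\cS(\Omega,Z)$ has one element since $m\le3$. Proposition~\ref{tame} with $Y=X$ yields a map $g$ that is $1$-close to $f$, $M'$-tame on $\Omega$, and equal to $f_\psi$ on $X$. It is a diffeomorphism onto $f(\Omega)$ with $|g-f|\le L\psi$, and it is $L^2M'$-bi-Lipschitz by Lemma~\ref{bilip}. The derivatives of $g$ and $f_\psi$ agree almost everywhere on $X$, so for $1\le j\le k$,
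\[
\int_\Omega|D^jg-D^jf|^p\le\int_\Omega|D^jf_\psi-D^jf|^p+C\int_{\Omega\setminus X}\bigl(\psi^{-q}+|D^jf|^p\bigr).
\]
The right-hand side tends to $0$ by \eqref{badset}. \qed

\medskip
If $q\ge m$, Lemma~\ref{bad} shows that $X=\Omega$ for $\eta$ small. Proposition~\ref{smooth} and Lemma~\ref{bilip} then give the conclusion with $g=f_\psi$, in every dimension.

\section{Density of the class $R_{m-\lfloor q\rfloor-1}$}\label{secR}

We now prove Theorem~\ref{thmR}. Let $\ell=\lfloor q\rfloor$ and let $f$ be $L$-bi-Lipschitz. The dilations $(1+2\gamma)f(\cdot/(1+2\gamma))$ converge to $f$ in $W^{k,p}(Q)$ as $\gamma\to0$, so we may assume that $f$ is defined on $\Omega=Q_{1+2\gamma}$. Take $\delta$, $\kappa$ and $M$ as in Section~\ref{secLow}. Let $c\le10^{-3}$ be a constant depending only on $m$, to be fixed in Part~2.

Given a small $\eta>0$ and $z\in[0,\eta)^m$, let $\cK$ be the family of closed cubes of the grid $z+\eta\Z^m$ that meet $\overline Q_{1+\eta}$. Their union is a box $K\subset Q_{1+\gamma}$, with $\ell$ dimensional skeleton $K^\ell$. The dual skeleton $T$ is the set of $x$ such that at least $\ell+1$ coordinates of $x-z$ belong to $\eta(\Z+\frac12)$. It is a locally finite union of planes of dimension $m-\ell-1$.

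\Part{1}{Choice of the grid.}

For $r\le m\eta$, let
\[
E_r=\bigl\{x\in Q_{1+\gamma}:\beta_f(x,r')>10c\kappa/m\text{ for some }r'\le r\bigr\},
\]
and let $n(r)$ be the number of cubes of $\cK$ that meet $K^\ell\cap E_r$. Averaging over translations in the manner of Federer and Fleming \cite{FF}, we show that
\begin{equation}\label{mean}
\fint_{[0,\eta)^m}n(r)\,dz\le\eta^{q-m}\omega(r),
\end{equation}
where $\omega$ is independent of $\eta$ and $\omega(r)\to0$ as $r\to0$.

If $k=1$, then $\ell=q=0$ and we may take $\omega(r)=2^m|E_r|$, by Rademacher's theorem. If $k\ge2$, Vitali's lemma and Lemma~\ref{bad} give disjoint balls $B_{r_i}(x_i)$ with $r_i\le r$ such that the balls $B_{5r_i}(x_i)$ cover $E_r$ and
\[
\sum_ir_i^{m-q}\le C\int_{\bigcup_iB_{r_i}(x_i)}|D^2f|^q .
\]
The domain of integration then has measure $O(r^q)$, so the sum tends to $0$ with $r$. The ball $B_{5r_i}(x_i)$ meets a bounded number of cubes. The proportion of $z$ for which it meets $K^\ell$ is at most $C(r_i/\eta)^{m-\ell}\le C'(r_i/\eta)^{m-q}$. This proves \eqref{mean}.

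The integer $n(r)$ is nondecreasing in $r$. By \eqref{mean}, for almost every $z$ it vanishes when $r$ is small. We may therefore choose $z$, and then $0<s\le c\eta$, such that
\begin{equation}\label{choice}
n(m\eta)\le2\eta^{q-m}\omega(m\eta)\qquad\text{and}\qquad K^\ell\cap E_{10s}=\emptyset .
\end{equation}
A cube of $\cK$ is \emph{bad} if it meets $K^\ell\cap E_{m\eta}$. Let $G$ be the union of the cubes of $\cK$ that meet no bad cube, and let $Z=G\cup K^\ell$.

\Part{2}{Construction of a homeomorphism that is regular near $Z$.}

Take a smooth function $\zeta:\R^m\to[0,1]$, equal to $0$ on the bad cubes and to $1$ on $G$, with $|D^j\zeta|\le C_j\eta^{-j}$. As in \cite[Section~5]{BPVS}, we use the radius
\[
\psi'=c\eta\,\zeta+s(1-\zeta).
\]
We fix $c$ so small that $\psi'$ is a smooth scale. Every $x\in Z$ satisfies $\beta_f(x,10\psi'(x))\le\kappa$:
\begin{itemize}
\item if $x\in K^\ell$ lies in a bad cube, then $\psi'(x)=s$ and $x\notin E_{10s}$;
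\item if $x\in K^\ell$ lies in no bad cube, then $x\notin E_{m\eta}$;
\item if $x\in G$, then $\psi'(x)=c\eta$ and $B_{10c\eta}(x)\subset B_{m\eta}(v)$ for a vertex $v\notin E_{m\eta}$.
\end{itemize}
Proposition~\ref{smooth} gives a map $h$ that is $\delta$-close to $f$ and $M$-tame near $Z$, both at scale $\psi'$. It equals $f$ outside $Z+B_{4c\eta}$, and it equals the ordinary convolution $f_{c\eta}$ on $G$.

\Part{3}{Taming away from the dual skeleton.}

The set $U=Z+Q_{\eta/2}$ is the open star of the subcomplex $Z$ in the barycentric subdivision of the grid. It deformation retracts onto $Z$, so $\cS(U,Z)$ has one element. We also have $K\setminus T\subset U$: if $x\in K\setminus T$, rounding those coordinates of $x$ that are not midway between two grid values gives a point of $K^\ell$. The scale
\[
\psi=\min\bigl\{c\eta,\ \tfrac1{100}\dist(\cdot,\R^m\setminus U)\bigr\}
\]
therefore satisfies
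\begin{equation}\label{lower}
\psi\ge c\min\{\eta,\dist(\cdot,T)\}\qquad\text{on }Q_{1+\eta/2}.
\end{equation}
On $Z+B_{4c\eta}$ we have $\psi=c\eta\ge\psi'$, so $h$ is $\delta$-close to $f$ at scale $\psi$. Let $Y=\{x:B_{c\eta}(x)\subset G\}$. Then $Y[1]\subset G$, and the two scales coincide on $G$.

Proposition~\ref{tame} gives a map $g$ that is $1$-close to $f$, $M'$-tame on $U$, and equal to $f_{c\eta}$ on $Y$. By Lemma~\ref{bilip} and \eqref{lower}, it is $L^2M'$-bi-Lipschitz and its restriction to $Q$ belongs to $R_{m-\ell-1}$.

\Part{4}{Convergence.}

Since $T$ has codimension $\ell+1>q$, estimate \eqref{lower} gives $\int_{\sigma\cap Q}\psi^{-q}\le C\eta^{m-q}$ for every $\sigma\in\cK$. Hence $g\in W^{k,p}(Q)$: for $k=1$ the map is Lipschitz, and for $k\ge2$ the set $T$ has codimension at least $2$ and is removable. The set $Q\setminus Y$ is covered by $Cn(m\eta)$ cubes, so by \eqref{choice},
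\[
|Q\setminus Y|\le\int_{Q\setminus Y}\psi^{-q}\le C\omega(m\eta).
\]
We have $|g-f|\le Lc\eta$ and, for $1\le j\le k$,
\[
\int_Q|D^jg-D^jf|^p\le\int_Q|D^jf_{c\eta}-D^jf|^p+C\int_{Q\setminus Y}\bigl(\psi^{-q}+|D^jf|^p\bigr).
\]
The right-hand side tends to $0$ with $\eta$. \qed

\section{Proof of Theorem~\ref{thmHigh}}

We keep the notation $\ell=\lfloor q\rfloor$.

\subsection{Sufficiency}

Assume that $\pi_{\ell+1}(\TO)\simeq\{0\}$. It suffices to approximate the map $g$ of Section~\ref{secR}, for fixed $\eta$, by regular embeddings whose bi-Lipschitz constant depends only on $L$.

Let $W$ be the interior of $K$. For $0<\mu<\eta/4$, set
\[
Z_\mu=W\setminus(T+Q_\mu),\qquad Y_\mu=Q\setminus(T+Q_{2\mu}),\qquad
\psi_\mu=\tfrac1{100}\min\{\mu,\dist(\cdot,\R^m\setminus W)\}.
\]
In each coordinate, expand the middle interval of length $2\mu$ of every edge onto the whole edge, and collapse the rest to the vertices. This gives a homotopy equivalence of pairs $(W,Z_\mu)\simeq(K,K^\ell)$. As $K$ is contractible and $K^\ell$ is homotopy equivalent to a wedge of $\ell$-spheres, $K/K^\ell$ is homotopy equivalent to a wedge of $(\ell+1)$-spheres. By Fact~\ref{KS}~$(iii)$, $\cS(W,Z_\mu)$ has one element.

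The map $g$ is regular near $Z_\mu$. At scale $\psi_\mu$ we have $Y_\mu[1]\subset Z_\mu\cap Q_{1+\eta/2}$, and by \eqref{lower} $g$ is tame on $Y_\mu[1]$ with a constant independent of $\mu$ and $\eta$. We apply Proposition~\ref{tame} with $g$ in the roles of both $f$ and $h$. We obtain maps $g_\mu$ equal to $g$ on $Y_\mu$, tame on $W$ and bi-Lipschitz, with constants depending only on $L$. They converge uniformly to $g$, and for $1\le j\le k$,
\[
\int_Q|D^jg_\mu-D^jg|^p\le C\mu^{-q}|Q\setminus Y_\mu|+C\int_{Q\setminus Y_\mu}|D^jg|^p .
\]
Since $|Q\setminus Y_\mu|=O(\mu^{\ell+1})$ and $\ell+1>q$, this tends to $0$ with $\mu$.

\subsection{Necessity}

Let $\alpha$ be a nonzero element of $\pi_{\ell+1}(\TO)$. Then $\ell\ge2$, and so $k\ge2$. Write $x=(x',x'')\in\R^{\ell+1}\times\R^{m-\ell-1}$. For $|z|<1/20$, consider the sphere
\[
S_z=z+\{|x'|=1/2,\ x''=0\}.
\]

\Part{1}{There exist a bi-Lipschitz map $f\in W^{k,p}(Q;\R^m)$, regular on $\{x'\ne0\}$, and a smooth structure $\Sigma'$ on $\R^m$, equal to $\Sigma_f$ on $Q$, whose class in each $\cS(\R^m,S_z)$ is nontrivial.}

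Let $Z=\{|x'|\ge1/4\}$, $Z'=\{|x'|\le1/8\}$ and $\psi=\min\{1,|x'|\}/100$. We may represent $\alpha$ by a map $(\R^m,Z)\to(\TO,*)$ that also sends $Z'$ to the base point. By Fact~\ref{KS}~$(iii)$, there is a structure $\Sigma$, standard near $Z\cup Z'$, whose class in $\cS(\R^m,Z)$ is $\alpha$. The inclusion $S_z\subset Z$ is a homotopy equivalence, so the class of $\Sigma$ in $\cS(\R^m,S_z)$ is nontrivial.

Let $\varepsilon>0$ be small and let $\delta\le\varepsilon$ be given by Proposition~\ref{tame} with $L=1$. Since $\cS(\R^m,Z')$ has one element, $\Sigma=\Sigma_h$ for a homeomorphism $h$ that is fixed on $Z'$ and as close to $\Id$ as we wish. In particular, we can arrange that $|h-\Id|\le\delta\psi$.

Let $Y=\overline Q_2\cap\{|x'|\ge0.3\}$. The set $Y[1]$ is relatively compact in $Z$, so $h$ is $M$-tame on it for some $M$. Moreover, $U_\psi=\{x'\ne0\}$ deformation retracts onto $Z$. Proposition~\ref{tame} gives a map $f$ that is $\varepsilon$-close to $\Id$, tame on $\{x'\ne0\}$, and equal to $h$ on $Y$. It is bi-Lipschitz and satisfies $|D^jf|\le C|x'|^{1-j}$ on $Q$. As $q<\ell+1$, it belongs to $W^{k,p}(Q)$.

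If $\varepsilon$ is small enough, Proposition~\ref{glue} applies to $h^{-1}\circ f$ with the constant scale $1/100$ and the sets $\overline Q$ and $\overline Q\cap\{|x'|\ge1/3\}$. We obtain an isotopy $(G_t)$, fixed near every $S_z$, such that $h\circ G_1=f$ on $Q$. We take $\Sigma'=G_1^*\Sigma$.

\medskip
Suppose now that $f$ is the $W^{k,p}(Q)$ limit of regular $L$-bi-Lipschitz embeddings $f_i$. Then $f_i\to f$ uniformly, and $D^2f_i\to D^2f$ in $L^q$ by \eqref{GN} applied to $f_i-f$. Let $\kappa>0$ be small, depending only on $L$.

\Part{2}{For every small $r_0>0$, there exist $u=f_i$ and $S=S_z$ such that}
\begin{equation}\label{goodsphere}
|u-f|\le\kappa r_0\ \text{ on }Q,\qquad \beta_u(x,r)\le\kappa\ \text{ for all }x\in S,\ r\le4r_0 .
\end{equation}

We take $r_0\le1/100$ so small that $r_0|D^2f|\le\kappa$ on $Q\cap\{|x'|\ge1/3\}$. Consider a ball of radius $r\le4r_0$, centered on one of the spheres $S_z$, on which $\beta_{f_i}>\kappa$. The integral of $|D^2f|^q$ on it is $O(r^m)$. For $r_0$ small, Lemma~\ref{bad} thus shows that the integral of $|D^2(f_i-f)|^q$ on it is at least $c_1r^{m-q}$. By Vitali's lemma, the centers of all such balls are covered by balls of radii $5r_n$ with
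\[
\sum_nr_n^{m-q}\le C\|D^2(f_i-f)\|_{L^q}^q .
\]
The set of $z$ for which $S_z$ meets a ball of radius $5r_n$ has measure at most $Cr_n^{m-\ell}\le Cr_n^{m-q}$. For $i$ large, some $S_z$ misses all these balls, and \eqref{goodsphere} follows.

\Part{3}{Interpolation between $u$ and $f$.}

Let $d=\dist(\cdot,S)$. Choose $0<s<r_0/2$ with $s|D^2u|\le\kappa$ on $B_{0.9}$. From now on we use the scale
\[
\psi=\tfrac1{100}\sqrt{d^2+s^2},
\]
which is smooth on $\{d<1/4\}$. Take a smooth function $\theta$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $\chi_1=\theta(d/s)$, $\chi_3=1-\theta(d/r_0)$ and $\chi_2=1-\chi_1-\chi_3$, so that $|D\chi_n|\le C/\psi$. Define on $B_{0.9}$
\[
F=\chi_1u+\chi_2u_\psi+\chi_3f .
\]

Let $d(x)<3r_0$ and $r=\psi(x)$. The ball $B_{10r}(x)$ lies in a ball centered on $S$ of radius $110r\le4r_0$. By \eqref{goodsphere}, there is an affine map $P$ with $|u-P|\le110\kappa r$ on $B_{10r}(x)$; in particular $|DP\,v|\ge(1/L-C\kappa)|v|$ for all $v$. Each map $w\in\{u,u_\psi,f\}$ whose coefficient does not vanish identically on $B_r(x)$ satisfies
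\begin{equation}\label{nearaffine}
|w-P|\le C\kappa r,\qquad |Dw-DP|\le C\kappa\qquad\text{on }B_r(x).
\end{equation}
For $u_\psi$ this is \eqref{kernel}. For $u$ we have $r\le s$, and for $f$ we have $r_0/200\le r\le r_0$. In these two cases the first bound follows from \eqref{goodsphere}, and the second follows from the first and from $r|D^2w|\le\kappa$.

Consequently $F$ satisfies \eqref{nearaffine} as well, with $C$ depending only on $m$ and $k$. For $\kappa$ small, $F$ is regular and injective on $B_r(x)$. We also get $|F-u|\le C\kappa\psi$ on all of $B_{0.9}$.

If $F(y)=F(y')$, this last bound forces $|y-y'|<\psi(y)$. If $d(y)<3r_0$, then $y=y'$ by the above. Otherwise $F=f$ at both points, and again $y=y'$. Thus $F$ is an embedding. Both $F$ and $f$ are regular on $\{d<3r_0\}$ and they coincide on $\{d>2r_0\}$, so $\Sigma_F=\Sigma'$ on $B_{0.9}$.

\Part{4}{Conclusion.}

The embedding $u^{-1}\circ F$ of $B_{0.9}$ is within $CL\kappa\psi$ of the identity, and equals the identity on $\{d<s\}$. For $\kappa$ small, we may apply Proposition~\ref{glue} with $\varepsilon=1$, $X=B_{0.8}$ and $Y=\{d<s/2\}$. We get an isotopy $(H_t)$ of $\R^m$, fixed near $S$, with $u\circ H_1=F$ on $B_{0.8}$.

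On $H_1(B_{0.8})\supset B_{0.75}$, the structure $(H_1^{-1})^*\Sigma'$ equals $\Sigma_u$, which is standard. Since $\cS(\R^m,\overline B_{0.7})$ has one element and $S\subset B_{0.7}$, this structure has trivial class in $\cS(\R^m,S)$. The same is then true of $\Sigma'$, contrary to Part~1. Hence $f$ is not approximable. \qed

\section{Concluding remarks}\label{secRemarks}

\subsection{Approximation without bi-Lipschitz bounds}

The proof of necessity uses the common bi-Lipschitz constant. For point singularities this can be avoided, so that the unrestricted higher order Ball--Evans problem also has a negative answer. The construction is the classical cone over an exotic diffeomorphism; compare \cite{Munkres,Gong}.

\begin{proposition}\label{cone}
Let $m\ge7$, $\Theta_m\not\simeq\{0\}$ and $q>m-1$. There is an embedding in $W^{k,p}(Q;\R^m)$ that is not the $W^{k,p}$ limit of any sequence of regular embeddings. It can be chosen of class $C^\infty$ or, if $q<m$, bi-Lipschitz.
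\end{proposition}

\begin{proof}
Since $\Theta_m\not\simeq\{0\}$, some diffeomorphism $\gamma$ of the unit sphere does not extend to a diffeomorphism of the closed ball. Let $f(x)=\theta(|x|)\gamma(x/|x|)$, with $\theta(t)=e^{-1/t}$ or, if $q<m$, with $\theta(t)=t$. Suppose that regular embeddings $f_i$ converge to $f$. By Fubini's theorem, a subsequence converges in $W^{k,p}(\partial B_r)$ for some $r<1$, hence in $C^1(\partial B_r)$ as $q>m-1$.

For $i$ large, linear interpolation between $f_i$ and $f$ is a smooth family of embeddings of $\partial B_r$. By the isotopy extension theorem, $\Psi\circ f_i=f$ on $\partial B_r$ for some diffeomorphism $\Psi$ of $\R^m$. Then $\Psi\circ f_i$ is a diffeomorphism from $\overline B_r$ onto $\overline B_{\theta(r)}$. After rescaling it extends $\gamma$, a contradiction.
\end{proof}

\subsection{Dimension four}

Fact~\ref{KS} is not available for $m=4$, and the difficulty is not only one of method. By Gong's extension theorem \cite{Gong}, for $p<m$ a smoothly embedded sphere in $\R^m$ bounds the image of a ball under a bi-Lipschitz $W^{2,p}$ map that is regular near the boundary. By the argument of Proposition~\ref{cone}, the analogue of Theorem~\ref{thmLow} for $m=4$, $k=2$ and $3<p<4$ would imply the smooth four dimensional Schoenflies conjecture.

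\subsection{Degenerate homeomorphisms}

The bi-Lipschitz assumption gives compactness of the rescalings of $f$ in Lemma~\ref{tameLocal}, and invertibility of its affine approximations in Proposition~\ref{smooth}. We do not know whether every $W^{2,p}$ homeomorphism in dimension two or three is a strong limit of diffeomorphisms.

\begin{thebibliography}{99}
\footnotesize
\bibitem{Ball} J.~M. Ball, Singularities and computation of minimizers for variational problems, in \emph{Foundations of Computational Mathematics (Oxford, 1999)}, Cambridge Univ. Press, 2001.
\bibitem{Bethuel} F.~Bethuel, The approximation problem for Sobolev maps between two manifolds, \emph{Acta Math.} 167 (1991).
\bibitem{BPVS} P.~Bousquet, A.~C. Ponce, J.~Van Schaftingen, Strong density for higher order Sobolev spaces into compact manifolds, \emph{J. Eur. Math. Soc.} 17 (2015).
\bibitem{CH} D.~Campbell, S.~Hencl, Approximation of planar Sobolev $W^{2,1}$ homeomorphisms by piecewise quadratic homeomorphisms and diffeomorphisms, \emph{ESAIM Control Optim. Calc. Var.} 27 (2021).
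\bibitem{CHT} D.~Campbell, S.~Hencl, V.~Tengvall, Approximation of $W^{1,p}$ Sobolev homeomorphism by diffeomorphisms and the signs of the Jacobian, \emph{Adv. Math.} 331 (2018).
\bibitem{Carleson} L.~Carleson, The extension problem for quasiconformal mappings, in \emph{Contributions to Analysis}, Academic Press, 1974.
\bibitem{DP} S.~Daneri, A.~Pratelli, Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
\bibitem{EK} R.~D. Edwards, R.~C. Kirby, Deformations of spaces of imbeddings, \emph{Ann. of Math.} 93 (1971).
\bibitem{FF} H.~Federer, W.~H. Fleming, Normal and integral currents, \emph{Ann. of Math.} 72 (1960).
\bibitem{Gong} J.~Gong, A Schoenflies extension theorem for a class of locally bi-Lipschitz homeomorphisms, arXiv preprint.
\bibitem{Hamilton} A.~J.~S. Hamilton, The triangulation of 3-manifolds, \emph{Quart. J. Math. Oxford} 27 (1976).
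\bibitem{Hencl} S.~Hencl, Ball--Evans approximation problem: recent progress and open problems, arXiv preprint, 2025.
\bibitem{HP} S.~Hencl, A.~Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, \emph{J. Eur. Math. Soc.} 20 (2018).
\bibitem{IKO} T.~Iwaniec, L.~V. Kovalev, J.~Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, \emph{Arch. Ration. Mech. Anal.} 201 (2011).
\bibitem{KM} M.~A. Kervaire, J.~W. Milnor, Groups of homotopy spheres I, \emph{Ann. of Math.} 77 (1963).
\bibitem{Kiikka} M.~Kiikka, Diffeomorphic approximation of quasiconformal and quasisymmetric homeomorphisms, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 8 (1983).
\bibitem{KS} R.~C. Kirby, L.~C. Siebenmann, \emph{Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}, Ann. of Math. Studies 88, Princeton Univ. Press, 1977.
\bibitem{Moise} E.~E. Moise, Affine structures in 3-manifolds V, \emph{Ann. of Math.} 56 (1952).
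\bibitem{Munkres} J.~Munkres, Obstructions to the smoothing of piecewise-differentiable homeomorphisms, \emph{Ann. of Math.} 72 (1960).
\bibitem{Nirenberg} L.~Nirenberg, On elliptic partial differential equations, \emph{Ann. Scuola Norm. Sup. Pisa} 13 (1959).
\bibitem{Stein} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.
\bibitem{TV} P.~Tukia, J.~V\"ais\"al\"a, Lipschitz approximation and quasiconformal extension, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 6 (1981).
\bibitem{Vaisala} J.~V\"ais\"al\"a, Piecewise linear approximation of lipeomorphisms, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 3 (1977).
\end{thebibliography}

\end{document}
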